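\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sB}{\mathsf{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{mainth}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[lemma]{Fact}
\numberwithin{equation}{section}

\begin{document}

\title[]{Boundedness of capture components in the moduli space of bicritical rational functions}
\author{Claude}
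\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every capture component in the moduli space of bicritical rational functions of any degree $d\ge2$ has compact closure. This answers a question of Nie and Pilgrim and, for $d=2$, settles the capture case of Milnor's boundedness problem. The proof rests on a priori bounds for the complement of the periodic Fatou components. These components are allowed to touch, and the bounds remain valid as the attracting multiplier approaches the unit circle in any manner.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $d\ge2$ be an integer. A rational function $f\in\bC(z)$ of degree $d$ is {\em bicritical} if it has exactly two critical points $c_1,c_2\in\hC$, as every quadratic one does. It is then a Galois covering with cyclic deck group. The M\"obius conjugacy classes of such functions form the moduli space $\cM_d\cong\bC^2$ \cite{Milnor00}. The function $f$ is hyperbolic if both critical orbits converge to attracting cycles. A {\em hyperbolic component} is a connected component of the set of hyperbolic classes, and it is {\em bounded} if its closure in $\cM_d$ is compact. The {\em generation} of a preperiodic point, or of a Fatou component, is the least $j\ge0$ for which its image under $f^j$ is periodic. For generalities on complex dynamics, see \cite{MilnorBook}.

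\subsection{The boundedness problem}
A hyperbolic component without attracting fixed points is of one of three types \cite{Rees90,Milnor93}. It is {\em disjoint} if there are two attracting cycles, and {\em bitransitive} if both critical points lie in the immediate basin of one cycle. It is a {\em capture component} if one critical point lies in a Fatou component that is not periodic.

In \cite{Milnor93}, Milnor asked which hyperbolic components of $\cM_2$ are bounded. Components with an attracting fixed point, and certain bitransitive ones, are unbounded by results of Makienko \cite{Makienko00}; see also \cite{Tan02}. Disjoint components are bounded, by Epstein \cite{Epstein00} for $d=2$ and by Nie and Pilgrim \cite{NP} for all $d$. The argument of \cite{NP} depends on these components being semialgebraic. In \cite[\S1]{NP} it is left open whether a capture component can be unbounded, and even whether one can be bounded.

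For general rational functions, Luo \cite{Luo22} studied geometrically finite degenerations, and Dudko and Luo \cite{DLuo} proved that components of disjoint type with Sierpi\'nski carpet Julia sets are bounded. As reported in \cite[\S1.1]{DLuo}, Kahn has presented an approach to carpet components of all types, which requires disjoint small Julia sets. In a capture component, however, the periodic Fatou components may touch. They always do when both the degree and the period are $2$; see \cite{DFGJ}.

\subsection{Main result: the boundedness of capture components}
We settle the capture case without any restriction on the Julia set.

\begin{mainth}\label{th:bounded}
For every $d\ge2$, every capture component of $\cM_d$ is bounded.
\end{mainth}

Together with \cite{Epstein00,NP}, this shows that an unbounded hyperbolic component of $\cM_d$ either has an attracting fixed point or is bitransitive. Bitransitive components are not treated here.

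\subsection{Petals, sectors, and a priori bounds}\label{sec:apriori}
Let $f$ represent a point of a capture component $\cH$. We call its periodic Fatou components $U_0\ni c_1,U_1,\ldots,U_{n-1}$ the {\em petals}, so that $f(U_i)=U_{i+1}$ and $n\ge2$, and we put $F:=f^n$. Let $W$ be the Fatou component containing $c_2$. Its generation $\ell$ is at least $2$, because $W=f^{-1}(f(W))$.

The petals are Jordan domains, and each has at most one boundary point in common with the other petals (Proposition \ref{th:contact}). This point is its {\em root}. If the petals do not touch, we choose as roots a cycle of boundary points fixed by $F$. The boundary of a petal minus its root is a {\em side}. Put
\begin{gather*}
 K:=\bigcup_i\overline{U_i}\quad\text{and}\quad\Omega:=\hC\setminus(K\cup Z),
\end{gather*}
where $Z$ consists of the points $f^j(c_2)$, $1\le j<\ell$, and of all $f$-preimages of the fixed points outside $K$. The components of $K$ are contractible, $f^{-1}(\Omega)\subset\Omega$, and $f:f^{-1}(\Omega)\to\Omega$ is a covering.

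For a petal $U$, realize the universal cover of $\Omega$ as the strip $S=\bR\times(0,1)$ so that the bottom $\bR$ lies over the side of $U$. Lebesgue measure on $\bR$ defines a measure $\mu$ on the side, the {\em flux}. We write $p(x):=x+i/2$ for the {\em midline}. Gluing $S$ to $U$ along the side produces a conformal disk $X=X_U$ with an immersion $\pi:X\to\hC$. We give $X$ its hyperbolic metric. Let $c\in U$ be the critical point of $F:U\to U$, and put $v:=F(c)$.

A {\em sector} is an access to a root from $\Omega$. There are $n$ sectors, and $f$ permutes them cyclically. The coordinate $\zeta$ of a sector realizes the universal cover of $\Omega$ as the upper half-plane, with the sector at $\infty$ and its two sides along $(-\infty,-1)$ and $(1,\infty)$. In these coordinates, the inverse branch of $f$ from $f(\Sigma)$ to a sector $\Sigma$ is asymptotic at $\infty$ to $\zeta\mapsto a_\Sigma\zeta$ with $a_\Sigma\ge1$ (Fact \ref{th:depth}). Put
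\begin{gather*}
 \tau:=1+\sum_\Sigma\log a_\Sigma,
\end{gather*}
and call $\tau^{-1}\log|\zeta|$ the {\em depth}. Each end of $S$ has such a coordinate, and we let $o^\pm\in X$ be the two points $\zeta=i$.

Let $m_0$ be the multiple of $n$ given by Proposition \ref{th:generation}; it depends only on $\cH$. For $L\ge2$, let $E_L$ be the set of points on the sides whose image under $f^{m_0}$ is neither a root nor of depth $>L$. It is a finite union of compact intervals.

\begin{mainth}[A priori bounds]\label{th:apriori}
The quantity
\begin{gather*}
 M=M(f):=\tau+\mu(E_2)+\sum_U\diam_{X_U}\{c,v,o^-,o^+\}
\end{gather*}
is bounded on every capture component.
\end{mainth}

Our framework is the near-degenerate regime of Kahn \cite{Kahn06} and Kahn--Lyubich \cite{KL09}. The disks $X$ are a variant of Kahn's pseudo-quadratic-like maps; for touching small Julia sets, compare Dudko--Lyubich \cite{DL23}. The rescaling of hyperbolic disks to trees follows McMullen \cite{McMullen09} and Luo \cite{Luo22}. The main difficulty is that a sector carries curve families of infinite width, so that the series law yields nothing when wide families pass through iterated preimages of the roots. We show that such passages propagate along almost every curve and have bounded generation. The multiplier enters Theorem \ref{th:apriori} through a single use of the Schwarz lemma, and no bounds for neutral dynamics are needed.

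Section \ref{sec:background} collects the topological and conformal tools. Theorem \ref{th:bounded} is deduced from Theorem \ref{th:apriori} in Section \ref{sec:bounded}, and Theorem \ref{th:apriori} is proved in Section \ref{sec:proof}. The two combinatorial statements quoted above are proved in Appendices \ref{sec:contact} and \ref{sec:generation}.

\section{Background}\label{sec:background}

Constants denoted by $C$ or implied by $O(\cdot)$ are independent of $f$ in $\cH$, and $L$ denotes a sufficiently large integer. Put $K^m:=f^{-m}(K)$ and $\Omega^m:=f^{-m}(\Omega)$. The components of the $f^m$-preimages of petals and of sides are the components and sides {\em of level $m$}. Iterated preimages of roots are {\em junctions}; distinct Fatou components touch only at junctions. All curves are assumed to avoid the junctions and the iterated preimages of $Z$. This costs no extremal width.

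\begin{fact}\label{th:model}
The Julia set of $f$ is connected \cite{Milnor00}. By \cite{MSS83,McMullen88}, all functions in $\cH$ are conjugate near their Julia sets, by homeomorphisms of $\hC$, to one postcritically finite hyperbolic bicritical function $f_*$. By Pilgrim \cite[Theorem 1.1]{Pilgrim96}, every Fatou component of a postcritically finite bicritical function that is not conjugate to a polynomial is a Jordan domain.

Adjust the conjugacy in $f^{\ell-1}(W)$ so that it matches the points $f^{\ell-1}(c_2)$, and lift it to the components of higher generation. It is then a conjugacy outside the preimage of the petals. So questions about homotopy classes of lifts can be decided for $f_*$. We call a set {\em small} if its diameter in the sphere of $f_*$ is small. Since $f_*$ is hyperbolic, Fatou components of large generation are small, and so are the lifts of a fixed path in $\overline\Omega\setminus Z$ under high iterates.
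\end{fact}

\begin{fact}\label{th:width}
The extremal width $\cW$ of curve families (see \cite[Appendix]{KL09}) is subadditive, and it does not decrease when each curve is replaced by a subarc. For a holomorphic map $\phi$ we have $\cW(\phi\cF)\le\cW(\cF)$. If $\phi$ is at most $D$ to $1$ on the union of the curves, then also $\cW(\cF)\le D\,\cW(\phi\cF)$. If each curve of $\cF$ contains disjoint subarcs from $\cF_1,\ldots,\cF_N$, then
\begin{gather}
 \cW(\cF)\le N^{-2}\sum_i\cW(\cF_i),\label{eq:series}
\end{gather}
as one sees by taking $1/N$ times the maximum of admissible metrics. Finally, in a horizontal strip of height $1$ or $\pi$, the Euclidean metric shows that for every interval $I\subset\bR$,
\begin{gather}
 \cW\bigl(\text{curves of diameter}\ge1/2\text{ that meet }\{\operatorname{Re}\in I\}\bigr)\le C(|I|+1).\label{eq:strip}
\end{gather}
\end{fact}

\begin{fact}\label{th:depth}
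The flux satisfies $\mu(I)\le\mu(f(I))$ for every interval $I$ in a side of level $1$ on a petal. Indeed, the inverse branch lifts to a map between strips that preserves the bottom, and by the maximum principle it does not increase the height.

Next, the inverse branch $g$ at a sector preserves the upper half-plane and maps each of $(-\infty,-1)$ and $(1,\infty)$ into itself. Hence
\begin{gather*}
 g(\zeta)=a\zeta+b+\int\frac{d\nu(t)}{t-\zeta}
\end{gather*}
for a positive measure $\nu$ on $[-1,1]$. The inequalities $g(1+)\ge1$ and $g(-1-)\le-1$ give $\nu([-1,1])\le a-1$ and $|b|\le a$. Therefore
\begin{gather}
 g(\zeta)=a_\Sigma\zeta\bigl(1+O(1/\zeta)\bigr)\quad\text{and}\quad a_\Sigma\ge1.\label{eq:sector}
\end{gather}
So at large depth, $g$ is univalent, covers all points of slightly larger depth, and changes the depth by at most $2$. In $S$, the corresponding branch of $F^{-1}$ is close to the translation by $(\tau-1)/\pi$.
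\end{fact}

\begin{fact}\label{th:thin}
The following is a form of Kahn's canonical foliation \cite{Kahn06}. The map $\pi$ is injective on $\bR\times(0,1/2)$. There are at most $C$ intervals $J\subset\bR$, whose union has a complement of length at most $C$, such that $\pi$ is injective on each {\em thin rectangle} $J\times(0,1)$ and the top of this rectangle lies over a single side.

Indeed, $\bR\times(0,1/2)$ is the set where the bottom has harmonic measure $>1/2$. So these half-strips embed disjointly in $\Omega$. Their complement is a hyperbolic surface with geodesic boundary, whose area is fixed by the Gauss--Bonnet formula. Hence, for a small fixed $\varepsilon$, the midline is within $\varepsilon$ of the midline of another lifted side, except on a set of bounded length. Let $J$ be the interval on which this holds for one such side. On $J\times(0,1)$, that side and the bottom are the two lifted sides of largest harmonic measure. So the rectangles embed, and inequivalent pairs of sides give disjoint rectangles. Disjoint simple arcs represent only boundedly many homotopy classes.
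\end{fact}

\begin{fact}\label{th:disks}
Let $V$ be a component of level $m$. Along each of its sides of level $m$, glue to $V$ the universal cover of the adjacent component of $\Omega^m$. The result is the {\em disk of $V$ of level $m$}, and $f^m$ lifts to a proper map from it onto the disk $X$ of the petal $f^m(V)$. Its ideal boundary consists of the tops of the strips and of one point for each junction of level $m$ on $\partial V$. (Small circles about a junction give a family of crosscuts of infinite width.)

For a petal $U$, write $X^m$ for its disk of level $nm$, so that $X^0=X$. The function $F$ and the inclusion lift to commuting holomorphic maps
\begin{gather*}
 F,\iota:X^{m+1}\to X^m.
\end{gather*}
Here $F$ is equivalent to $z\mapsto z^d$ on the unit disk, and $\iota$ is an immersion that is the identity on $U$.

A point of a midline sees, with a definite visual angle, the unit interval on either side of the ideal point above it. It also lies within a bounded distance of the convex hull of $U$, since $\partial U$ has harmonic measure $\ge1/2$ there.

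We use two classical properties of a holomorphic map $\phi$ between disks. If $\phi$ maps an ideal arc $I$ into the ideal boundary, then $\phi(z)$ sees $\phi(I)$ with at least the angle with which $z$ sees $I$ (L\"owner's lemma). Moreover, the hyperbolic norm of the derivative satisfies
\begin{gather}
 1-\|\phi'(z)\|\le2e^{2\dist(z,w)}\bigl(1-\|\phi'(w)\|\bigr);\label{eq:beardon}
\end{gather}
see \cite{BM04}.
\end{fact}

\section{Proof of Theorem \ref{th:bounded}}\label{sec:bounded}

The first two subsections set up notions that are also used in Section \ref{sec:proof}.

\subsection{Gaps and strands}
A {\em gap} is a path in $\Omega$ whose endpoints, its {\em feet}, lie on sides and which is not homotopic into a side. During homotopies the feet may slide along the sides. A {\em corner} is a gap that lifts to a path joining $(-\infty,-1)$ and $(1,\infty)$ in the coordinate of a sector. It is {\em $L$-deep} if this lift has depth $>L$ everywhere. A sufficiently small gap is a corner.

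A {\em gap of level $m$} is a lift of a gap under $f^m$. A lift of a corner is homotopic in $\Omega^m$ to an arbitrarily small arc around a junction, and we say that it {\em sits} there. By \eqref{eq:sector}, an $L$-deep gap is also a gap of level $1$ and has $(L-2)$-deep image, and its lift sitting at a root is $(L-2)$-deep.

The gaps of level $m$ of a curve $\gamma$ are those components of $\gamma\setminus K^m$ that are gaps of level $m$. There are finitely many. Every gap begins and ends with a gap of each level: otherwise its first arc in $\Omega^m$ would return to the same side, and so would be the whole gap and inessential.

Between two consecutive gaps of level $m$, the curve meets $K^m$ only in the closure of one component $V$. The two gaps together with the arc between them form a {\em strand of level $m$ in $V$}. A strand lifts to a crosscut of the disk of $V$.

\begin{definition}
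A gap $\gamma$ is {\em $L$-irregular} unless $f^{m_0}(\gamma)$ begins and ends with $L$-deep gaps. A strand of level $n$ in a petal is {\em $L$-mixed} if exactly one of its two gaps is $L$-deep.
\end{definition}

\begin{lemma}\label{th:narrow}
The $L$-irregular gaps and the $L$-mixed strands have width at most $C_LM$.
\end{lemma}

\begin{proof}
The iterate $f^{m_0}$ maps $E_L\setminus E_2$ into a set of flux $O(L\tau)$, so $\mu(E_L)\le C_LM$ by Fact \ref{th:depth}. An $L$-irregular gap either has a foot in $E_L$, or has an image containing a gap that meets depth $L$. So the first claim follows from \eqref{eq:strip}.

Let $y^\pm$ be points on midlines of $X^1$, and let $\xi^\pm$ be the ideal points above them. Then
\begin{gather}
 \cW(\text{strands separating }\xi^-\text{ from }\xi^+)\le C\bigl(\dist(y^-,y^+)+1\bigr).\label{eq:separate}
\end{gather}
Indeed, after discarding a bounded width, the ends of the strands avoid the unit intervals adjacent to $\xi^\pm$. Realize $X^1$ as a strip with ends $\xi^\pm$. By Fact \ref{th:disks}, the points $y^\pm$ are at bounded distance from its center line, and the ends of the strands project between $y^-$ and $y^+$ up to a bounded error. Now \eqref{eq:strip} gives \eqref{eq:separate}.

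Let $A_L\subset\partial X^1$ be the arc about the root consisting of the points whose $\iota$-images have depth $>L$. Up to a bounded width, an $L$-mixed strand separates the endpoints of $A_L$. The midline points $y_L^\pm$ below these endpoints satisfy
\begin{gather*}
 \dist(y_L^\pm,c)\le\dist(F(y_L^\pm),v)+C\le C_LM,
\end{gather*}
because $F(y_L^\pm)$ is within $O(L\tau)$ of $o^\pm$.
\end{proof}

\subsection{Sequences of curves}
Fix a sequence $(f_k)$ in $\cH$ and a nonprincipal ultrafilter, along which all limits are taken. We drop the index $k$. Thus a curve is a sequence of curves, a family is a sequence of families, and a statement about them is required to hold for a set of indices in the ultrafilter.

A gap is {\em deep} if it is $L$-deep for every $L$, and {\em regular} if it is $L$-irregular for no $L$. A deep gap is a gap of every level, and all its iterates are deep.

A curve is {\em tame} if none of its iterates, itself included, contains an $L$-irregular gap or an $L$-mixed strand for any $L$. It is {\em coherent} if, whenever an iterate contains a deep gap, all gaps of all levels of that iterate are deep. The {\em generation} of a coherent curve $\gamma$ is the least $g$, if there is one, such that $f^g(\gamma)$ contains a deep gap.

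\begin{lemma}\label{th:tame}
A tame curve is coherent, and it has a generation if it contains a gap of some level. If a coherent curve has generation $g$, then its gaps of any level $\ge g$ are its gaps of level $g$, and they sit at junctions of generation exactly $g$.
\end{lemma}

\begin{proof}
Suppose that an iterate $\gamma$ of a tame curve contains a deep gap. There are no mixed strands, so all gaps of level $n$ of $\gamma$ are deep, and hence have level $0$. The same holds for $F(\gamma),F^2(\gamma),\ldots$, which proves coherence. If a tame curve has a gap of level $m$, then its image under $f^{m+m_0}$ has a deep gap.

In the last assertion, the gaps of level $\ge g$ are lifts of deep gaps under $f^g$. If one of them sat at a junction of smaller generation, its image under $f^{g-1}$ would be deep.
\end{proof}

\subsection{Degenerating sequences}
The next lemma is known in substance; see \cite{Epstein00} for $d=2$ and \cite{NP} for holomorphic families. We include a proof for sequences.

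\begin{lemma}\label{th:degenerate}
Suppose that $[f_k]\to\infty$ in $\cM_d$. In suitable coordinates, $f_k$ converges locally uniformly on $\bC$ to a M\"obius transformation of finite order. Moreover, $c_1\to\infty$ and $f(c_1)\to0$, and one point of $Z$ stays bounded while another tends to $\infty$.
\end{lemma}

\begin{proof}
Put the critical points at $0$ and $\infty$. The critical values $v_1,v_2$ then lie in $\bC^\times$. Suppose that $v_1/v_2\not\to1$, and consider the interval of rescalings for which $\min|v_i|\le1\le\max|v_i|$. For all of them, $v_1$ and $v_2$ are a definite spherical distance apart. So $f(z)=N(tz^d)$, where $N$ lies in a compact set of M\"obius transformations and $t>0$ depends continuously on the rescaling. Since $[f_k]$ diverges, either $t\to0$ for all these rescalings or $t\to\infty$ for all of them. Taking $|v_1|=1$ in the first case and $|v_2|=1$ in the second, we find an attracting fixed point, which is absurd.

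We may therefore write
\begin{gather*}
 f(z)=1+\varepsilon^2\,\frac{z^d+A}{z^d-A},\quad A=1-\varepsilon B,\quad\varepsilon\to0.
\end{gather*}
Use the coordinate $y$ given by $z=1+\varepsilon y$. If $B\to\infty$, then $f\to0$ locally uniformly, and there is again an attracting fixed point. So $B$ converges, and $f$ tends to $T(y)=2/(dy+B)$.

The multiplier of the attracting cycle $(y_j)$ is
\begin{gather*}
 \prod_j\frac{d(\varepsilon^2-y_j^2)}{2(1+\varepsilon y_j)}.
\end{gather*}
Suppose that $T$ has infinite order. Then the $T$-orbit of $0=T(\infty)$ is infinite and stays in $\bC$, so no $y_j$ tends to $0$. Since the multiplier is bounded, no $y_j$ tends to $\infty$ either. Hence the cycle converges to a fixed point of $T$. This point has the same multiplicity for $T^n$ as for $T$, which contradicts $n\ge2$.

Two distinct fixed points of $f$ converge to fixed points of $T$. A fixed point in $K$ is the common root of all petals, so one of these two lies in $Z$. Its other preimages lie in $Z$ and tend to $\infty$.
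\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}, assuming Theorem \ref{th:apriori}]
Suppose that a sequence in $\cH$ diverges, and let $q$ be the order of the limit in Lemma \ref{th:degenerate}. Choose $R$ large, and let $R_k\to\infty$ so slowly that $f^q$ and $f^{qm_0}$ differ from the identity by $o(1)$ on $R<|y|<R_k$. Each concentric circle in this annulus separates two petals and separates two points of $Z$.

No subannulus $r<|y|<2r$ lies in $\Omega$. Otherwise its middle circle would have a lift under $f^q$, of degree one, homotopic to it in $\Omega$. By Fact \ref{th:model} it would be homotopic to arbitrarily small loops, and so could not separate two petals. Since $K\cup Z$ has boundedly many components, the width of the family of circles that meet $K$ tends to infinity.

By Theorem \ref{th:apriori} and Lemma \ref{th:narrow}, each of the countably many conditions in the definition of tameness excludes a bounded width. A diagonal choice therefore gives a tame circle $\gamma$ that meets $K$.

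A closed curve that meets $K$ and has no gaps other than corners is homotopic into $K$, and hence is null-homotopic in $\hC\setminus Z$. So $\gamma$ has a gap. This gap is regular, and by Lemma \ref{th:tame} all gaps of $f^{qm_0}(\gamma)$ are corners. Thus $f^{qm_0}(\gamma)$ is null-homotopic in $\hC\setminus Z$. This is impossible, since it is close to $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{th:apriori}}\label{sec:proof}

Suppose that $M\to\infty$ along a sequence in $\cH$. We show that each term in the definition of $M$ is $o(M)$.

\subsection{Limit trees and their leaves}
A family is {\em narrow} if its width is $O(M)$. A set of curves is {\em negligible} if, for every $\varepsilon>0$, it is covered by countably many families $\cF_j$ with $\sum_j\lim\cW(\cF_j)/M<\varepsilon$. The words ``almost every'' refer to this notion. Countable unions of negligible sets are negligible. So is the set of curves having an iterate that contains a member of a given negligible set.

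\begin{lemma}\label{th:levy}
Almost every gap that is a gap of every level is deep.
\end{lemma}

\begin{proof}
By Fact \ref{th:thin} and \eqref{eq:strip}, we may assume that all iterates of the gap $\gamma$ lie in thin rectangles, and hence in boundedly many homotopy classes. So $f^a(\gamma)$ is homotopic to $f^b(\gamma)$ for arbitrarily large $a<b$. Lifting the homotopy repeatedly, we find arbitrarily small gaps in this class. Thus $f^b(\gamma)$ is a corner.

A lift of a corner is a gap only if it sits at a root. Hence, for every $j$, $\gamma$ is the lift of the corner $F^j(\gamma)$ at a root. By \eqref{eq:strip}, almost every corner lies in $\log|\zeta|>j+C$. Then $\gamma$ is $j$-deep by \eqref{eq:sector}.
\end{proof}

Fix a petal $U$. Let $\sX^m$ be the set of sequences of points of $X^m$, with the limit of $\dist/M$ as distance and with points at distance zero identified. Points at finite distance from one another form an $\bR$-tree. Let $\sT\subset\sX=\sX^0$ be the limit of the convex hull of $U$. It contains the limit of the midline. Segments are always nondegenerate.

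The maps $F$ and $\iota$ induce $1$-Lipschitz maps. Since $F$ is equivalent to $z^d$, it preserves the distance to its critical point. A connected set that avoids $v$ has $d$ isometric lifts under $F$. Composing one of them with $\iota$ gives a {\em branch of $h=\iota\circ F^{-1}$} on that set.

Represent a segment $\sigma$ by a geodesic segment, and identify the disk with $\bR\times(0,\pi)$ so that this segment lies on the center line. The vertical lines through it are the {\em leaves over $\sigma$}. A crosscut {\em crosses $\sigma$ at $s$} if it joins the two sides of the strip within $o(M)$ of the leaf through $s$. If the critical point does not project into $\sigma$, then $F$ is close to a translation in these coordinates over the interior of $\sigma$. A subarc of a leaf is {\em short} if its Euclidean length tends to $0$. We also call its images under the iterates of $f$ short.

Let $\sigma\subset\sT$. The leaves over interior points of $\sigma$ meet $U$. By \eqref{eq:strip}, all but a bounded measure of them avoid the points of $S$ of height $\ge1/2$ outside the thin rectangles. By Fact \ref{th:thin}, $\pi$ has bounded multiplicity on the union of these leaves, and each of them projects to a strand of level $0$. We identify a leaf with its projection, and call its two gaps its {\em end gaps}.

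Choose a subarc of length $\le\varepsilon$ in each leaf of a set of measure $w$. By the bounded multiplicity, these subarcs have width at least $(w-C)/(C\varepsilon)$ in $\hC$. This has two consequences. First, by a diagonal choice, the leaves over $\sigma$ are not negligible. Second,
\begin{gather}
 \text{almost no leaf has an iterate with a short subarc in a given narrow family.}\label{eq:short}
\end{gather}
In particular, by Lemma \ref{th:narrow}, all short subarcs of almost every leaf are tame.

\subsection{Neutral segments}
A segment $\sigma\subset\sT$ is {\em neutral} if, for every $m$, it is the isometric image under $\iota^m$ of a segment $\sigma^m\subset\sX^m$.

\begin{lemma}\label{th:lift}
Let $\sigma$ be neutral. For every $m$, almost every leaf $\lambda$ over $\sigma$ consists of two short, possibly trivial, arcs and of the $\iota^m$-image of a crosscut $\lambda^m$ of $X^m$. This crosscut crosses $\sigma^m$ at the point corresponding to $\lambda$.
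\end{lemma}

\begin{proof}
In strip coordinates, $\phi(t):=\operatorname{Re}\iota^m(t+i\pi/2)$ is $1$-Lipschitz, and its increase along $\sigma^m$ equals the length of $\sigma^m$ up to $o(M)$. So $\phi'\to1$ outside a set of measure $o(M)$. At the other points, the Schwarz lemma shows that $\iota^m$, after recentering, tends to the identity.

Hence, outside a set of leaves of measure $o(M)$, each leaf minus two short end pieces lifts to an almost vertical path. Continue this lift as far as possible. By \eqref{eq:strip}, the continuations of diameter $\ge1/2$ form a narrow family. Their images are short, so they occur for almost no leaf.
\end{proof}

The interior of $\lambda^m$ meets $K^{nm}$ only in $\overline U$. If $\sigma^m$ lies in the convex hull of $U$, then $\lambda^m$ meets $U$ and is a strand of level $nm$. If $\iota(\sigma^2)=\sigma^1$, the proof allows us to take for $\lambda^1$ the maximal continuation of $\iota(\lambda^2)$.

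\begin{lemma}\label{th:fixed}
Let $\sigma\subset\sT\setminus\{v\}$ be a segment fixed pointwise by a branch of $h$. Then $\sigma$ is neutral, and almost every leaf $\lambda$ over $\sigma$ equals $\iota(\lambda^1)$ and has deep end gaps.
\end{lemma}

\begin{proof}
Let $\sigma^1$ be the lift of $\sigma$ that defines the branch. Inductively, let $\sigma^{m+1}$ be the lift of $\sigma^m$ under $F$ that $\iota^m$ maps to $\sigma^1$. Both $F$ and $\iota$ map $\sigma^{m+1}$ isometrically onto $\sigma^m$, and each $\sigma^m$ lies in the convex hull of $U$.

After subdividing $\sigma$, we may assume that no critical point projects into the interior of the segments under consideration, and that the upper ends of the leaves fill an ideal arc $I$ over a single side. Let $I^m\subset\partial X^m$ be the corresponding arc facing $\sigma^m$. Since $I^1$ lies over a single side of level $n$, $\iota$ maps it either into the ideal boundary or into the interior. Since $F$ and $\iota$ commute, the same alternative holds for every $I^m$.

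In the first case, every $\lambda^m$ reaches the upper end of $\lambda$. The upper end gap is then a gap of every level, so it is deep by Lemma \ref{th:levy}.

We rule out the second case. There the upper ends $x_2,x_1,x_0$ of $\lambda^2,\lambda^1,\lambda$ are distinct and occur on $\lambda$ in this order. The arc $\delta$ from $x_2$ to $x_0$ is short, hence tame. It contains two gaps of level $2n$, ending at $x_1$ and at $x_0$. They cannot both have level $0$, so $\delta$ has a generation $g\ge1$. Thus $f^g(x_0)$ and $f^g(x_1)$ are deep, that is, their depths tend to infinity.

For a non-negligible set of leaves, we have the same $g$, the same side of level $g$ containing $x_0$, and the same end of this side at which the last gap of $\delta$ sits. This end is a junction of generation exactly $g$. So $f^{g-1}(x)$ is not deep for any $x$ between the upper ends of two of these leaves. Take three of them, over distinct points of $\sigma$. For the middle one, $F(x_1)$ lies between the upper ends of the other two, by Lemma \ref{th:lift}. But $f^{g-1}(F(x_1))=f^{n-1}(f^g(x_1))$ is deep, a contradiction.

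The lower ends are treated in the same way.
\end{proof}

\begin{lemma}\label{th:mixed}
Almost every leaf over a segment in $\sT$ has the following property. Suppose that one of its iterates contains a strand of level $n$ in a petal, and that one gap of this strand is short and is a lift under $F$ of a deep gap. Then the other gap is also a lift of a deep gap, and both sit at the same junction.
\end{lemma}

\begin{proof}
We work in the disk $X^1$ of the petal containing the strand. After applying a deck transformation of $F:X^1\to X$, we may assume that the first gap sits at the root. If the conclusion fails, then the strand is $L$-mixed for some $L$. Fix $L$, and use the notation from the proof of Lemma \ref{th:narrow}. Up to a bounded width, these strands have one end in $A_L$ and the other outside it, and the ends project to $[y_L^-,y_L^+]$. This segment has finite length in $\sX^1$.

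Cut $A_L$ at the root and at all integer depths, and project the pieces to $[y_L^-,y_L^+]$. For any sequence of pieces, the $F$-images of the gaps ending in it form a narrow family, since a piece has flux $O(\tau)$. Only countably many sequences have a nondegenerate projection in $\sX^1$. By \eqref{eq:short} and \eqref{eq:strip}, it suffices to show that these projections cover $[y_L^-,y_L^+]$ up to measure zero.

Suppose not. Choose two uncovered points $s_1\ne s_2$ such that neither $c$ nor the root projects into $[s_1,s_2]$. Let $I_j\subset A_L$ be the arc that projects to the unit interval about $s_j$ before rescaling. By \eqref{eq:sector}, $\iota(I_j)=F(I_j')$, where $I_j'$ is obtained from $I_j$ by a bounded change of depth. Since $s_j$ is uncovered, $I_j'$ also projects to $s_j$ in $\sX^1$.

By L\"owner's lemma, $\iota(s_j)$ sees $F(I_j')$ with a definite angle. So $\iota(s_j)$ projects to $F(s_j)$ on the segment $F([s_1,s_2])\subset\sT$. As $\iota$ is $1$-Lipschitz, it follows that $\iota=F$ on $[s_1,s_2]$. By Lemma \ref{th:fixed}, some crosscut with two deep gaps crosses $[s_1,s_2]$. Both of its ends lie in $A_L$. This is absurd, because one side of $[y_L^-,y_L^+]$ faces the complement of $A_L$.
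\end{proof}

\begin{lemma}\label{th:neutral}
The end gaps of almost every leaf $\lambda$ over a neutral segment $\sigma$ are regular. If $nm=m_0+n$ and $\sigma^m$ lies in the convex hull of $U$, then $f^{m_0}$ maps both gaps of $\lambda^m$ to deep gaps.
\end{lemma}

\begin{proof}
Let $\gamma$ be an end gap. If it is short, then it is tame and hence regular. Otherwise Lemma \ref{th:lift} shows that, for every $m$, $\gamma$ consists of one component of $\gamma\setminus K^{nm}$ and two short arcs $\delta_m^\pm$, which increase with $m$. If both are always trivial, then $\gamma$ is deep by Lemma \ref{th:levy}.

If not, each of them that is eventually nontrivial has a generation, independent of $m$, by Lemma \ref{th:tame}. Let $g$ be the larger generation, and take $m$ large. For $j\le g$, all gaps of level $n$ of $f^j(\gamma)$ lie in $f^j(\delta_m^\pm)$, with at most one exception.

For $j=g$, the gaps in $f^j(\delta_m^\pm)$ are deep, so the exceptional gap is deep by Lemma \ref{th:mixed}. Now let $j=g-1\ge0$. The gaps in the arc of generation $g$ then sit at junctions other than roots. By Lemma \ref{th:mixed}, a neighbor of such a gap is not deep, whereas a neighbor of a short deep gap is deep. So $f^{g-1}(\gamma)$ has no deep gap. Hence $\gamma$ is coherent of generation $g$. Proposition \ref{th:generation} gives $g\le m_0$, so $\gamma$ is regular.

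Now let $nm=m_0+n$. A gap of $\lambda^m$ may be the first gap of level $nm$ of an end gap, and then the claim follows from regularity. Otherwise it is followed by a short arc containing a whole end gap. That arc has generation $\le m_0$, and Lemma \ref{th:mixed} applies.
\end{proof}

We shall also use the following observation. Suppose that a crosscut of $X^1$ with two deep gaps crosses a segment issuing from $c$ at an interior point. Then
\begin{gather}
 \text{the ideal arc that it cuts off from }c\text{ lies in }A_L\text{ for every }L.\label{eq:cutoff}
\end{gather}
Indeed, both ends lie in $A_L$. Since $F$ is injective on $A_L$, this arc has visual angle at most $2\pi/d$ from $c$.

\subsection{The displacement of the critical point}
Here we use that the cycle is attracting.

\begin{lemma}\label{th:cv}
We have $c=v$ in $\sX$.
\end{lemma}

\begin{proof}
Let $\alpha\in U$ be the attracting fixed point of $F$, and let $\rho$ be the distance from $\alpha$ to $v$ in $X$. The distance from $\alpha$ to $c$ in $X^1$ is $\rho+O(1)$. The multiplier of $\alpha$ has modulus $\|F'(\alpha)\|/\|\iota'(\alpha)\|<1$, so a computation with $z^d$ gives
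\begin{gather*}
 1-\|\iota'(\alpha)\|\le1-\|F'(\alpha)\|\le Ce^{-2\rho}.
\end{gather*}
By \eqref{eq:beardon}, both derivatives have norm at least $1-Ce^{-2t}$ on the ball of radius $\rho-t$ about $\alpha$. So, as $t\to\infty$, both maps are locally close to isometries there.

Let $\sB^1\subset\sX^1$ and $\sB\subset\sX$ be the limits of the balls of radius $\rho$ about $\alpha$. It follows that both $F$ and $\iota$ map $\sB^1$ isometrically onto $\sB$. Thus $h$ defines an isometry of $\sB$ that preserves the radial direction and sends $v$ to $c$. Lifting $\sB$ repeatedly, we see that every segment in $\sB\cap\sT$ is neutral.

Suppose that $c\ne v$. The radii to $c$ and to $v$ part at the midpoint $b$ of $[c,v]$. Choose a segment $\sigma'$ on the radius of $\sB^1$ to $c$ such that
\begin{gather*}
 \iota(\sigma')\subset(b,c)\quad\text{and}\quad F(\sigma')\subset(b,v).
\end{gather*}
Let $nm=m_0+n$. The segment $h^m(F(\sigma'))$ and its lift to $\sX^m$ lie between $\alpha$ and an iterated preimage of $v$, hence in the convex hull of $U$. By Lemma \ref{th:neutral}, $F^{m-1}$ maps some crosscut $\lambda^m$ to a crosscut of $X^1$ that crosses $\sigma'$ and has two deep gaps.

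Take $u\in\sigma'$ on the side of this crosscut away from $c$, and fix $L$. By \eqref{eq:cutoff}, the complement of $A_L$, seen from $u$, shrinks to the direction of $c$. Let $\xi$ be an ideal point of $X$ outside $\iota(A_L)\cup F(A_L)$. Normalize $X^1$ at $u$, and realize $X$ as a half-plane with $\iota(u)$ at $i$ and $\xi$ at $\infty$. Then $\iota$ converges to a M\"obius map. It extends by reflection across $A_L$ without poles, so the pole of the limit is the direction of $c$. Hence $\xi$ lies in the direction of $c$ from $\iota(u)$.

The same argument for $F$ shows that $\xi$ lies in the direction of $v$ from $F(u)$. These two conclusions are incompatible, since $\iota(u)\in(b,c)$ and $F(u)\in(b,v)$.
\end{proof}

Put $r:=\dist(c,\cdot)$ on $\sX$. By Lemma \ref{th:cv}, no branch of $h$ increases $r$. Hence
\begin{gather}
 r(\iota^m(z))\le r(F^m(z))\quad\text{for every }z\in\sX^m.\label{eq:monotone}
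\end{gather}
Consider the midline points of bounded depth at one end of $S$. By Fact \ref{th:depth} and \eqref{eq:monotone}, $r$ does not increase when the depth is raised by $1$. (If $\tau=o(M)$, these points all coincide in $\sX$.)

\begin{lemma}\label{th:coherent}
At each end of $S$, the infimum of $r$ on the midline points of bounded depth is $0$. Moreover, almost every curve is coherent.
\end{lemma}

\begin{proof}
Suppose that the infimum is positive. Then these midline points, which form a connected set, all lie beyond a segment $[c,u]$. The branch of $h$ at the root fixes $c$ and sends the point $y_j$ of depth $j$ to $y_{j+1}$. Since $r(y_j)-r(y_{j+1})\to0$, this branch fixes $[c,u]$ pointwise. By Lemma \ref{th:fixed} and \eqref{eq:cutoff}, all ideal points beyond $u$ are deep. But $y_j$ sees an ideal interval of bounded depth with a definite angle. This proves the first assertion.

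Fix $\varepsilon>0$ and an integer $N$. For all large $L$, every end of every strip has a midline point with depth in $[L,L+1]$ and with $r<\varepsilon$. Consider the strands of level $n$ that have one $(L+9)$-deep gap and one gap that is not $L$-deep. By \eqref{eq:separate}, their width is at most $C\varepsilon M$.

Now consider a curve that contains a deep gap and a gap of level $n$ that is not $L$-deep. Either it contains such a strand for one of the values $L+10i$, $0\le i<N$, or for every $i$ it contains a corner whose least depth lies in $[L+10i,L+10i+9]$. For each $i$, those corners have width $O(\tau)$. By \eqref{eq:series}, the curves under consideration have width at most $C(N\varepsilon+1/N)M$. So they are negligible. Coherence now follows as in Lemma \ref{th:tame}.
\end{proof}

\subsection{The flux}
By Lemma \ref{th:coherent} and Proposition \ref{th:generation}, almost every gap that is not regular has no iterate containing a deep gap. Together with \eqref{eq:strip}, this gives the following for almost every such gap $\gamma$:
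\begin{gather}
 \begin{gathered}
 \text{every gap of every iterate of $\gamma$, lifted at either foot,}\\
 \text{crosses the midline over $E_L$ for some $L$.}
 \end{gathered}\label{eq:cross}
\end{gather}

Each side of level $m_0$ on $U$ meets the sets $E_L$ in increasing intervals. We call the union in $\sT$ of their images under $p$ a {\em track}. There are finitely many tracks, and each is connected.

\begin{lemma}\label{th:track}
Every track is a point.
\end{lemma}

\begin{proof}
Suppose that $p$ maps an interval $J\subset E_L$ onto a set containing a segment $\sigma$. By Fact \ref{th:disks}, the projection of the ideal arc above $J$ covers $\sigma$. So almost every leaf over $\sigma$ has an end gap with a foot in $J$, and this gap is not regular. By \eqref{eq:cross}, for every $m$ the leaf contains a point $\iota^m(z)$ such that $F^m(z)$ lies on a track. Almost no leaf passes through a given point of $\sX$. So we may assume that this track is nondegenerate.

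Assume that nondegenerate tracks exist, and let $R$ be the supremum of $r$ on them. If $r$ is infinite on one of them, we first subtract from $\dist(c,\cdot)$ the largest of the distances to chosen base points of these tracks, and then rescale. Since \eqref{eq:monotone} holds before rescaling with an error $o(M)$, this does not affect what follows.

We claim that $R$ is attained. Choose $L_1$ so large that the points of depth $\ge L_1$ lie in the two sides of level $m_0$ adjacent to the root. Let $R_1$ be the supremum of $r$ on the midline points of bounded depth $\ge L_1$. By monotonicity, it is attained at a depth $\le L_1+1$. By Lemma \ref{th:coherent}, it is attained at $c$ or on a nondegenerate track.

Apply the first paragraph to an interval $J\subset E_L\setminus E_{L_1}$, with $nm=m_0$ and with $\sigma$ pointing away from $c$. Then $F^m(z)$ has bounded depth $\ge L_1$. On a leaf over $\sigma$, the function $r$ is smallest on $\sigma$. So \eqref{eq:monotone} gives $r\le R_1$ on $p(J)$, unless $p(J)$ is a point. The claim follows, because $E_{L_1}$ has flux $O(M)$ and hence has compact image in each track.

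Let $u$ be a point of a nondegenerate track with $r(u)=R$. This track contains a terminal segment $\sigma$ of $[c,u]$. Fix $m$ and $\varepsilon$, and apply the first paragraph to a leaf over a point within $\varepsilon$ of $u$. We obtain $z$ such that $\iota^m(z)$ lies on this leaf and $r(F^m(z))\le R$.

Since $F^m$ is a composition of maps equivalent to $z^d$, some preimage $z'$ of $c$ is no farther from $z$ than $c$ is from $F^m(z)$. By \eqref{eq:monotone}, $\iota^m(z')=c$. Thus the $1$-Lipschitz map $\iota^m$ carries $[z',z]$, which is no longer than $[c,u]$, over all but $\varepsilon$ of $[c,u]$. Letting $\varepsilon\to0$ diagonally, we see that $\sigma$ is neutral. By Lemma \ref{th:neutral}, the end gaps of almost every leaf over $\sigma$ are regular. This contradicts the first paragraph.
\end{proof}

We can now show that $\mu(E_L)=o(M)$ for every $L$. Otherwise there is an embedded rectangle $Q=J\times(0,1)$, inside a thin rectangle, with $J\subset E_L$ and $\lim|J|/M>0$. Its vertical lines are gaps that are not regular. By Lemma \ref{th:levy}, there are an $m$ and a component $V$ of level $nm$ such that a non-negligible set of these lines meets $\overline V$ inside $Q$.

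Either $V\subset Q$, or every component of $V\cap Q$ reaches a vertical side of $Q$. So $V\cap Q$ contains a path $\beta$ that crosses a subrectangle of width comparable to $M$. Each vertical line of this subrectangle has intersection number $\pm1$ with $\beta$. Hence one of its strands of level $nm$ in $V$ separates the endpoints of $\beta$ in the disk of $V$.

By \eqref{eq:cross} and Lemma \ref{th:track}, almost every such strand meets one of countably many sets of hyperbolic diameter $o(M)$ in that disk. Apply \eqref{eq:strip} in the strip whose center line passes through the endpoints of $\beta$. It shows that these strands are negligible, a contradiction.

Thus $\mu(E_L)=o(M)$. For large $L$, the set $E_L$ contains an interval of flux comparable to $\tau$, so $\tau=o(M)$. Lemmas \ref{th:cv} and \ref{th:coherent} now give $c=v=o^\pm$ in $\sX$ for every petal. Hence $M=o(M)$, and this contradiction proves Theorem \ref{th:apriori}.\qed

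\appendix

\section{Contacts between petals}\label{sec:contact}

\begin{proposition}\label{th:contact}
The boundary of a petal contains at most one point that lies on the boundary of another petal. Such a point is fixed by $F$.
\end{proposition}

\begin{proof}
We may assume that $f=f_*$. Let $\Lambda=\partial U_i\cap\partial U_j$ with $i\ne j$. The map $f$ is injective on the closure of every petal other than $U_0$. So $F$ maps $\Lambda$ injectively into itself. It is expanding, and it maps $\Lambda'=\bigcap_mF^m(\Lambda)$ homeomorphically onto itself, so $\Lambda'$ is finite \cite[Lemma 18.8]{MilnorBook}. Every orbit in $\Lambda$ tends to $\Lambda'$ and hence, by expansion, lands in it. Injectivity gives $\Lambda=\Lambda'$.

Join the center of each petal to its contact points by internal rays. This gives a finite graph on which $f$ acts as an automorphism, transitively on the centers. Let $\Gamma$ be the component containing $c_1$, and suppose that it has edges. A center at maximal distance from a given center does not disconnect $\Gamma$. By transitivity, $\Gamma\setminus\{c_1\}$ is connected.

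Since $f$ is injective on $\Gamma$, the images of $\Gamma\setminus\{c_1\}$ under the deck group are pairwise disjoint. So the set $\Theta\subset\bR/\mathbb{Z}$ of angles of $\Gamma$ at $c_1$ is unlinked from its translates by multiples of $1/d$. It therefore lies in an arc of length $<1/d$. Hence $f$ preserves the cyclic order of edges at $c_1$, as it does at all other vertices.

The first return map of $\Gamma$ thus extends to an orientation-preserving homeomorphism of the sphere of finite order, which is conjugate to a rotation. It fixes no center, whereas its power $F$ fixes all centers. So $F$ acts trivially on the edges of $\Gamma$, and all angles in $\Theta$ are fixed under multiplication by $d$. Distinct fixed angles are at least $1/(d-1)$ apart, so $\Theta$ is a single point.
\end{proof}

\section{A bound on the generation of coherent gaps}\label{sec:generation}

We use the terminology of Section \ref{sec:bounded}. The notions of coherence and generation do not involve $m_0$.

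\begin{proposition}\label{th:generation}
There are a multiple $m_0$ of $n$, depending only on $\cH$, and a family $\cE$ of strands of bounded width with the following property. If a coherent gap $\gamma$ has generation $g$, and no iterate of $\gamma$ contains a member of $\cE$, then $g\le m_0$.
\end{proposition}

\begin{proof}
Let $Y$ be the disk of level $\ell-1$ of the petal containing $w=f^\ell(c_2)$. Let $A\subset\partial Y$ be the arc formed by the root and the two ideal sides adjacent to it. Of $A$ and its complement, call {\em major} one whose visual angle from $w$ is at least $\pi$. Let $\eta$ be the geodesic ray from $w$ to the midpoint of the major arc. Define $\cE$ to consist of the strands that meet $\eta$ and have both ends on the other arc. In the unit disk centered at $w$, these curves have length $\ge1$, so $\cE$ has bounded width.

The disk of $W$ of level $2\ell-1$ covers $Y$ with degree $d$, branched only over $w$. The lifts of $\eta$ cut it into $d$ {\em wedges}, each of which contains exactly one lift of the arc that is not major.

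Now let $g$ be large, and let $t$ be a junction of generation $g$. The iterate $f^{g-1}$ maps the Fatou components touching $t$ to the images, under a nontrivial deck transformation, of the petals at a root. Among these images only $U_0$ can be periodic. So at most one component at $t$, its {\em parent}, has generation $<g$. The others, its {\em children}, have generation $g$. A child has only one junction of generation $g$ on its boundary, unless it is a preimage of $W$ under $f^{g-\ell}$. In that case we call it a {\em bridge}. There is at most one bridge at each junction.

By Lemma \ref{th:tame}, the gaps of level $g$ of $\gamma$ sit at junctions $t_0,\ldots,t_N$ of generation $g$. The strands between them lie in nonperiodic components. The petal $U$ on which $\gamma$ starts is the parent at $t_0$, and the petal on which it ends is the parent at $t_N$. We claim that $\gamma$ ends on $U$, and that every component containing one of its strands is joined to $t_0$ by a chain of at most three touching components of generation $\ge g-\ell$.

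This is clear if $t_j=t_0$ for all $j$. Otherwise there is a bridge $B$ at $t_0$, and a strand in $B$ joins two different junctions. By coherence, $f^g$ maps this strand to a strand of level $\ell-1$ with both ends in $A$. If $A$ were not major, this image would miss $\eta$. The corresponding strand in $W$ would then stay in one wedge and so return to the same junction. Hence $A$ is major. Put $U_i=f^{g-\ell}(U)$; this petal touches $W$.

Suppose first that $i\ne0$. Let $V$ be the parent at another junction of $B$. The iterate $f^{g-\ell}$ maps it onto a nonperiodic deck image $V'$ of $U_i$, so $V$ has generation $g-\ell+1$. Only one junction of $W$ of generation $\ell$ lies on $\partial V'$, because $f$ is injective on $\overline{V'}$. So if $V\to V'$ is univalent, then $B$ is the only bridge on $V$.

Otherwise $f^{g-2\ell+1}$ maps $V$ univalently onto $W$. The strands of $\gamma$ in $V$ then map to strands in $Y$ with both ends outside $A$, and these miss $\eta$. So each of them stays in one wedge, and a wedge contains only one junction that carries a bridge. In both cases, $\gamma$ can leave $V$ and its children only through $B$. This proves the claim for $i\ne0$.

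Suppose next that $i=0$, so that $f(W)$ touches $U_1$. We show by induction on the generation that a bridge with one junction on a petal $U_a$ has all its junctions on $U_a$. This holds for $W$ by symmetry. For the inductive step, the case $a=0$ is immediate, since $f^{-1}(\partial U_1)=\partial U_0$.

Let $a\ne0$, and take a Jordan curve through $U_{a+1}$, the image of the bridge, and two of its junctions. The critical values are joined by an arc through $U_1$, $f(W)$, and a junction of generation $\ell-1$. This arc is disjoint from the curve, so the curve does not separate the critical values. Hence it lifts homeomorphically, which completes the induction. Thus $\gamma$ meets only children at the junctions of $B$, and the claim follows.

By the claim and Fact \ref{th:model}, if $g$ exceeds a constant depending only on $\cH$, then $\gamma$ is homotopic to a small gap. So it is a corner. Since it joins $U$ to itself, the petals do not touch. Then $U$ is the only component at $t_0$, so $N=0$. Hence $\gamma$ is homotopic to an arbitrarily small arc around $t_0$, which is not a root. This is impossible for a gap.
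\end{proof}

\end{document}
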